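\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\LG}{\check G}
\newcommand{\Lg}{\check{\mathfrak g}}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\Nt}{\tilde{\mathcal N}}
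\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Flt}{\widetilde{\mathcal F\ell}}
\newcommand{\Dhat}{\hat D}
\newcommand{\Shat}{\hat S}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\bs}{\backslash}
\newcommand{\Ltimes}{\overset{\rm L}{\times}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}

\title[Two realizations of an affine Hecke algebra]
{Two geometric realizations of an affine Hecke algebra: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Bezrukavnikov's theorem, which describes Iwahori
equivariant and monodromic sheaves on the affine flag variety of a reductive
group by coherent sheaves on Steinberg varieties of the dual group. We obtain
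all three equivalences, with their monoidal and module structures, for every
reductive group and every algebraically closed base field. The proof does not use
the geometric Satake equivalence, central sheaves, or the
Arkhipov--Bezrukavnikov equivalence. One criterion identifies both sides with
complexes of Soergel bimodules. On the coherent side its main hypothesis comes
down to the signs of torus weights on $\mathbb P^1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the result}

\subsection{Two categorifications}
The affine Hecke algebra of a reductive group $G$ is an algebra of functions on
the loop group. By Kazhdan--Lusztig and Ginzburg \cite{KL,CG}, it is also the
equivariant $K$-group of the Steinberg variety of the dual group. Each
description suggests a monoidal category, and Bezrukavnikov \cite{B} proved that
the two categories are equivalent. Our purpose is to prove his theorem directly
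from the geometry of the two sides.

\subsection{Statement of the result}

\subsubsection{The constructible side}
Let $G$ be a connected reductive group over an algebraically closed field $k$,
and let $F=k((t))$. Fix a maximal torus $T$ and a Borel subgroup containing it.
Let $I\subset G(F)$ be the corresponding Iwahori subgroup and $I^0$ its
pro-unipotent radical. The projection
$\pi:\Flt=G(F)/I^0\to\Fl=G(F)/I$ is a $T$-torsor.

Sheaves have coefficients in $\K=\overline{\mathbb Q}_l$, with
$l\ne\operatorname{char}k$. Let $D_{II}$ and $D_{I^0I}$ be the $I$-equivariant
and $I^0$-equivariant constructible derived categories of $\Fl$. Let
$D_{I^0I^0}$ consist of the $I^0$-equivariant constructible complexes on $\Flt$
that are $T$-monodromic with unipotent monodromy. Convolution $*$ is defined using
the ordinary direct image. It makes $D_{II}$ and $D_{I^0I^0}$ monoidal, the
latter without a unit, and makes $D_{I^0I}$ a bimodule over them.

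\subsubsection{The dual side}
Let $\LG$ be the dual group over $\K$, with Lie algebra $\Lg$ and nilpotent cone
$\cN$. Let $\gt\to\Lg$ and $\Nt\to\Lg$ be the Grothendieck and Springer maps. Put
$St=\gt\times_{\Lg}\gt$ and $St'=\gt\times_{\Lg}\Nt$; these agree with the
derived fiber products. A subscript $\cN$ means set-theoretic support over $\cN$.

\begin{Thm}[\cite{B}, Theorem 1]\label{main}
There are equivalences
\begin{align}
D_{I^0I^0}&\cong D^b(Coh^{\LG}_{\cN}(St)),\label{I0I0}\\
D_{I^0I}&\cong D^b(Coh^{\LG}(St')),\label{I0I}\\
D_{II}&\cong DGCoh^{\LG}(\Nt\Ltimes_{\Lg}\Nt).\label{II}
\end{align}
The first and the third are monoidal for convolution. The second intertwines the
left actions of the categories \eqref{I0I0} and the right actions of the
categories \eqref{II}.
\end{Thm}

\subsection{Description of the strategy}
After a unit is added, each side of \eqref{I0I0} contains invertible objects
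$\nabla_w$, indexed by the extended affine Weyl group. Theorem \ref{crit} says that a
category generated by such objects consists of complexes of Soergel bimodules,
provided four conditions hold: the braid relations, a quadratic relation, the
vanishing
\begin{equation}\label{key}
\Hom^\bullet(\one,\nabla_w)=0\qquad(w\neq e),
\end{equation}
and the existence of a module category of rank one. The module is a Whittaker
category on one side and comes from the Kostant slice on the other.

For constructible sheaves \eqref{key} is obvious. For coherent sheaves it is the
heart of the matter. We deduce it, together with the braid relations, from one
estimate of torus weights (Proposition \ref{weights}). The equivalences
\eqref{I0I} and \eqref{II} then follow by passing to modules and bimodules over
one algebra object.

\subsection{Relation to earlier work}
The proof in \cite{B} starts from the Satake equivalence and Gaitsgory's central
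sheaves \cite{Ga}. It extends the equivalence of \cite{AB} to monodromic sheaves,
constructs a functor on perfect complexes, and reaches all coherent complexes by
cohomological estimates. Dhillon and Taylor \cite{DT2} gave a more conceptual
argument, valid over $\Z$ and for arbitrary monodromy. It rests on their
Whittaker and bi-Whittaker equivalences \cite{DT1} and on an analysis of
$t$-structures. None of these steps occurs below.

Our plan is Soergel's \cite{So}. Bezrukavnikov and Riche \cite{BR2,BR3} carried
it out for modular coefficients; see also \cite{Lo}. They use central sheaves on
the constructible side. On the coherent side they obtain the Ext vanishing from
Harish-Chandra bimodules and localization in positive characteristic, and they
point out the need for a direct understanding of that side. Proposition
\ref{weights} supplies one in characteristic zero. That proposition, its use to
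prove \eqref{key}, and the resulting organization of the proof are our
contribution.

Most other ingredients are known, and we reprove them in the form we need.
\begin{itemize}
\item The bimodule category is Abe's \cite{Abe}. The arguments with tilting
objects go back to \cite{BBM,BY}, and cofree monodromic sheaves are used in
\cite{CD,Zhu}.
\item The Whittaker module comes from \cite{BY,HNY}. Dhillon, Li, Yun and Zhu
\cite{DLYZ} cut it down to rank one by a subgroup acting at infinity, as we do,
and describe the constructible side by Soergel bimodules in much greater
generality.
\item The coherent kernels and their braid relations are due to Riche and
Bezrukavnikov--Riche \cite{Ri,BR1}. The Kostant slice is used as a Soergel
functor in \cite{Do,MR}.
\item The weight estimate is in the tradition of \cite{Ke,Te}, and it uses the
loop space view of the Steinberg variety \cite{BZN}. Eberhardt \cite{Eb} recently
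identified the part of the multiplicative coherent category attached to the
finite Weyl group with Soergel bimodules, by a different weight argument and
Hochschild homology.
\item Passages from monodromic to equivariant categories appear in
\cite{B,CD,DLYZ}.
\end{itemize}

\section{Outline of the argument}

\subsection{Further notations and conventions}
Triangulated categories are taken with their $\K$-linear stable
$\infty$-enhancements; for $l$-adic sheaves and convolution see \cite{LZ,Zhu}.
Functors are derived. \emph{To generate} means to generate under shifts, cones and
direct summands.

Let $\Lambda$ be the coweight lattice of $G$, $W_f$ the Weyl group, and
$W=W_f\ltimes\Lambda$ the extended affine Weyl group, with length function $\ell$.
Let $\Sigma\supset\Sigma_f$ be the sets of affine and finite simple reflections,
and $\Omega\subset W$ the subgroup of elements of length zero. For $s\in\Sigma$,
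let $\alpha_s\in\Lambda$ be a root of $\LG$ whose reflection is the image of $s$
in $W_f$. For $s\in\Sigma_f$ we take the simple root.

Put $S=\Sym(\Lambda\otimes\K)$, the ring of functions on the Cartan subalgebra of
$\Lg$. Let $\fm$ be the ideal of the origin and $\Shat$ the completion at $\fm$.
The group $W$ acts on $S$ and $\Shat$ through $W_f$. We fix a trivialization of
the Tate twist.

\subsection{Quoted results}
Besides standard sheaf theory and the Bruhat and Birkhoff decompositions, we use
the following.

\smallskip\noindent(Q1) \emph{The Bernstein presentation}
\cite[Appendix]{Ri}, \cite[\S1.1]{BR1}. The braid group $Br$ has generators
$\tilde w$ ($w\in W$), with $\tilde x\tilde y=\widetilde{xy}$ whenever lengths add.
Suppose $\LG$ is the product of a simply connected group and a torus. Then $Br$ is
also presented by generators $\tilde s$ ($s\in\Sigma_f$) and $\theta_\lambda$
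($\lambda\in\Lambda$), subject to the finite braid relations,
$\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
\[
\tilde s\theta_\lambda=\theta_\lambda\tilde s\ \text{ if }s\lambda=\lambda,\qquad
\theta_\lambda=\tilde s\theta_{s\lambda}\tilde s\ \text{ if }
s\lambda=\lambda-\alpha_s .
\]
For dominant $\lambda$ we have $\theta_\lambda=\tilde\lambda$.

\smallskip\noindent(Q2) \emph{The Kostant slice} \cite{Ko}. Let $(e,h,f)$ be a
principal triple in a split reductive Lie algebra $\fg$ of characteristic zero.
The slice $\fs=f+\fg^e$ consists of regular elements and maps isomorphically to
the adjoint quotient. Its preimage in the Grothendieck resolution maps
isomorphically to the Cartan subalgebra.

\smallskip\noindent(Q3) \emph{Category theory} \cite{HA}.
\begin{enumerate}
\item[(i)] Let $\cH$ be an idempotent complete monoidal category, generated by a full
additive monoidal subcategory $\cT$ in which $\Hom^i=0$ for $i\neq0$. Then $\cH$
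is monoidally equivalent to the idempotent completion $K^b(\cT)^\natural$ of the
homotopy category. (Both ind-completions are additive presheaves on $\cT$ with
Day convolution; see \S4.8.1.)
\item[(ii)] Let $\cC$ be a monoidal category whose objects have duals. Let $\cM$
be an idempotent complete left $\cC$-module generated by the objects $X*m$, for one
$m\in\cM$. Suppose $X\mapsto\Hom(X*m,m)$ is represented by $A\in\cC$. Then $A$ is
an algebra, and $\Ind\cM$ is the category of right $A$-modules in $\Ind\cC$.
Evaluation at $m$ identifies $\Fun_\cC(\cM,\cM)$ with the category of left
$A$-modules in $\cM$ (4.8.5.8, 4.8.4.1).
\item[(iii)] A functor between two categories monadic over $\cM$ is an
equivalence if it commutes with the forgetful functors and with their left
adjoints (4.7.3.16). Pull-back of constructible complexes along a smooth
surjection of stacks of finite type is monadic (descent and 4.7.5.2).
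\item[(iv)] A non-unital monoidal category is unital if convolution with some
object, on either side, is isomorphic to the identity. The same holds for modules
(\S5.4.3).
\end{enumerate}

\subsection{Description of the content}
Section \ref{sec:crit} proves the criterion. Sections \ref{sec:con} and
\ref{sec:coh}, which are independent of each other, verify it on the two sides.
Section \ref{sec:eq} deduces Theorem \ref{main}.

\section{A criterion for a Hecke category}\label{sec:crit}

\subsection{Soergel bimodules}
Let $R$ be $S$ or $\Shat$, with fraction field $Q$. An object of $\cA_R$ is an
$R$-bimodule $M$, free of finite rank on the left, with a decomposition
$Q\otimes_RM=\bigoplus_{w\in W}M_w$ into left $Q$-subspaces such that
$mr=w(r)m$ for $m\in M_w$. Morphisms are bimodule maps that respect the
decompositions. The category is monoidal under $\otimes_R$, with
$M_x\otimes N_y$ placed in degree $xy$.

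Let $R_w$ be the rank one object in degree $w$. For $s\in\Sigma$ put
\[
B_s=\{(a,b)\in R_e\oplus R_s\mid a\equiv b\bmod\alpha_s\}\cong R\otimes_{R^s}R .
\]
Let $\SB_R\subset\cA_R$ be the full subcategory of finite direct sums of tensor
products of the $B_s$ and the $R_\omega$, $\omega\in\Omega$.

\begin{Thm}\label{crit}
Let $\cH$ be an idempotent complete monoidal category with
$\End^\bullet(\one)=R$, placed in degree zero. Let $\nabla_w$, $w\in W$, be
invertible objects with $\nabla_e=\one$, such that products of the
$\nabla_w^{\pm1}$ generate $\cH$. Assume the following.
\begin{enumerate}
\item[(A)] $\nabla_x*\nabla_y\cong\nabla_{xy}$ whenever lengths add, and
$\id*\,r=w(r)*\id$ on $\nabla_w$ for $r\in R$.
\item[(B)] For each $s\in\Sigma$ there is an exact triangle
$\nabla_s^{-1}\to\nabla_s\to\Cone(\alpha_s:\one\to\one)$.
\item[(C)] $\Hom^\bullet(\one,\nabla_w)=0$ for $w\ne e$.
\item[(D)] Some right $\cH$-module contains an object $E$ such that
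$\End^\bullet(\one)\to\End^\bullet(E)$ is an isomorphism and
$E*\nabla_w\cong E$ for all $w$.
\end{enumerate}
Then there is a monoidal equivalence $\cH\cong K^b(\SB_R)^\natural$ which is the
identity on $\End(\one)$.
\end{Thm}

The proof occupies the rest of this section.

\subsection{Tilting objects}
Put $\Delta_w=(\nabla_{w^{-1}})^{-1}$. Let $T_s$ be the fiber product of
$\nabla_s$ and $\one$ over $\Cone(\alpha_s)$. By (B) there are exact triangles
\begin{equation}\label{Ts}
\one\to T_s\to\nabla_s,\qquad \Delta_s\to T_s\to\one .
\end{equation}
Let $\cT$ consist of the finite direct sums of products of the $T_s$ and the
$\nabla_\omega=\Delta_\omega$. By \eqref{Ts} and (A), $\cT$ generates $\cH$. An
object has a \emph{$\nabla$-flag} if it is an iterated extension of objects
$\nabla_w$, without shifts. We define $\Delta$-flags in the same way.

\begin{Lem}\label{flags}
a) Right convolution with an object of $\cT$ preserves the existence of a
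$\nabla$-flag and the existence of a $\Delta$-flag.

b) Let $i\ne0$. Then $\Hom^i(\one,Y)=0$ if $Y$ has a $\nabla$-flag, and
$\Hom^i(X,Y)=0$ if $X$ has a $\Delta$-flag and $Y\in\cT$.
\end{Lem}

\begin{proof}
a) The object $\nabla_w*T_s$ is an extension of $\nabla_w$ and $\nabla_{ws}$, in
one order or the other. To see this, use the first triangle in \eqref{Ts} if $ws>w$,
and the second if $ws<w$. The case of $\Delta_w$ is symmetric, and the case of
$\nabla_\omega$ is clear.

b) The first claim follows from (C). For the second we may take $X=\Delta_w$. Then
$\Hom^i(X,Y)=\Hom^i(\one,\nabla_{w^{-1}}*Y)$, and we apply a).
\end{proof}

In particular, $\cH\cong K^b(\cT)^\natural$ by (Q3)(i). It remains to identify $\cT$.

\subsection{The functor to bimodules}
Let $\cF\subset\cH$ consist of the iterated extensions of products of the
$\nabla_w^{\pm1}$. It is closed under convolution and contains $\cT$. Put
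\[
V(X)=\Hom(E,E*X).
\]
The left and right actions of $\End(\one)$ on $X$ make $V(X)$ an $R$-bimodule.

\begin{Lem}\label{V}
The functor $V$ lifts to a monoidal functor $\cF\to\cA_R$ which takes exact
triangles to short exact sequences. We have $V(\nabla_w)\cong R_w$ and
$V(T_s)\cong B_s$.
\end{Lem}

\begin{proof}
By (D), $E*X$ is a finite direct sum of copies of $E$ for $X\in\cF$. Hence $V$ is
exact on $\cF$, and the map
\[
V(X)\otimes_RV(Y)\to V(X*Y),\qquad f\otimes g\mapsto(f*\id_Y)\circ g,
\]
is an isomorphism. By (A), $V(\nabla_w)\cong R_w$ as a bimodule, so every $V(X)$
is free on the left.

We now construct the decompositions. Let $\cH_Q$ be obtained from the homotopy
category of $\cH$ by tensoring morphisms with $Q$, using the left action of $R$.
A nonzero $r\in R$ acting on the right is invertible in $\cH_Q$. Indeed, this
holds on the generators by (A), hence on all objects. Therefore convolution
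descends to $\cH_Q$.

In $\cH_Q$ we have $\nabla_s\cong\nabla_s^{-1}$ by (B). Hence
$\nabla_x*\nabla_y\cong\nabla_{xy}$ for all $x,y$. By (C),
$\Hom^\bullet_{\cH_Q}(\nabla_x,\nabla_y)$ is $Q$ for $x=y$ and zero otherwise. So
each $X\in\cF$ splits canonically in $\cH_Q$ as $\bigoplus X_w$, where $X_w$ is a
direct sum of copies of $\nabla_w$. This splitting is functorial and compatible
with convolution. It gives the decomposition of $Q\otimes_RV(X)$.

Finally, (B) yields a surjection $R_s\to R/\alpha_s$, and $V(T_s)$ is the fiber
product of $R_s$ and $R_e$ over $R/\alpha_s$. Units of $R/\alpha_s$ lift to units
of $R$, so we may assume that the surjection sends $1$ to $1$. Thus
$V(T_s)\cong B_s$.
\end{proof}

\subsection{Full faithfulness}
We show that $\Hom(X,Y)\to\Hom_{\cA_R}(VX,VY)$ is bijective in three cases.

\emph{Case 1: $X=\one$ and $Y$ has a $\nabla$-flag.} For $Y=\nabla_w$ both sides
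are $R$ if $w=e$, and both vanish otherwise. On extensions the left side is exact,
by Lemma \ref{flags}(b), and the right side is left exact. So the claim follows
by induction on the length of the flag.

\emph{Case 2: $X=\Delta_w$ and $Y\in\cT$.} Convolve on the left with the
invertible object $\nabla_{w^{-1}}$. By Lemma \ref{flags}(a) this reduces us to
Case 1.

\emph{Case 3: $X$ has a $\Delta$-flag and $Y\in\cT$.} Induct on the flag of $X$ as
in Case 1, starting from Case 2.

Objects of $\cT$ have $\Delta$-flags. So $V:\cT\to\SB_R$ is a monoidal
equivalence, and Theorem \ref{crit} is proved. \qed

\section{Monodromic sheaves}\label{sec:con}

\subsection{Cofree objects}
Let $r=\dim T$. The logarithm of monodromy identifies unipotently monodromic
complexes on $T$ with bounded complexes of finite length $\Shat$-modules. We
normalize this so that a local system in degree $-r$ goes to its stalk. The
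ind-completion is then the category of $\fm$-torsion complexes. Convolution
becomes $\otimes_{\Shat}$, and $R\Gamma(T,-)$ becomes $-\otimes_{\Shat}\K$.

The unit $R\Gamma_\fm(\Shat)$ corresponds to the cofree unipotent local system
$\cL$, placed in degree zero, and $\End^\bullet(\cL)=\Shat$. Nakayama's lemma for
torsion complexes says
\begin{equation}\label{nak}
N\otimes_{\Shat}\K=0\ \Rightarrow\ N=0,\qquad
N\otimes_{\Shat}\K\cong\K\ \Rightarrow\ N\cong\cL .
\end{equation}

All this applies to each orbit $\tilde\jmath_w:IwI/I^0\to\Flt$, which is the
product of $T$ and an affine space. In $\Ind D_{I^0I^0}$ put
\[
\nabla_w=\tilde\jmath_{w*}\cL[\ell(w)],\qquad \Delta_s=\tilde\jmath_{s!}\cL[1].
\]
The object $\one=\nabla_e$ acts as the identity on monodromic sheaves, so it is a
unit by (Q3)(iv).

Let $j_{w*},j_{w!}\in D_{II}$ be the perverse costandard and standard sheaves.
Let $m\in D_{I^0I}$ be the skyscraper at the base point. Then $-*m=\pi_*$, while
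$m*-$ forgets equivariance. On monodromic sheaves $\pi_*$ commutes with both kinds
of extension, so
\begin{equation}\label{red}
\nabla_w*m\cong m*j_{w*},\qquad\Delta_s*m\cong m*j_{s!}.
\end{equation}

\begin{Prop}\label{conABC}
The objects $\nabla_w$ are invertible and satisfy (A), (B), (C) with $R=\Shat$.
\end{Prop}

\begin{proof}
If lengths add, the map $IxI\times^{I^0}IyI\to IxyI$ is a $T$-torsor, modelled on
the multiplication of $T$. So $\nabla_x*\nabla_y\cong\nabla_{xy}$ follows from
$\cL*\cL\cong\cL$. The left and right actions of $T$ on $I^0\bs IwI/I^0$ differ by
$w$. This proves (A). Condition (C) holds because $\tilde\jmath_w^*\one=0$ for
$w\neq e$.

The familiar calculation on $\mathbb P^1$ gives
$j_{s*}*j_{s!}\cong j_{e*}\cong j_{s!}*j_{s*}$; see \cite[\S2]{BBM}. By
\eqref{red}, $\pi_*$ takes both $\nabla_s*\Delta_s$ and $\Delta_s*\nabla_s$ to $m$.
Apply \eqref{nak}, first on the orbit of $s$ and then on the orbit of $e$. It
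shows that both products are $\one$. Together with (A), this gives the
invertibility of all $\nabla_w$.

The closure of the orbit of $s$ is a $T$-torsor over $\mathbb P^1$. The logarithm
of the monodromy of $\cL$ around the boundary divisor is $\pm\alpha_s$. Hence
$\tilde\jmath_e^*\nabla_s\cong\Cone(\alpha_s:\cL\to\cL)$, which gives (B).
\end{proof}

Let $\Dhat\subset\Ind D_{I^0I^0}$ be the subcategory generated by products of the
$\nabla_w^{\pm1}$. Invertible objects preserve compactness, so $\Dhat$ acts on
$D_{I^0I^0}$ and on $D_{I^0I}$.

\subsection{The Whittaker module}
Assume first that $\operatorname{char}k=p>0$. Let $U^-\subset G[t^{-1}]$ be the
preimage of the opposite maximal unipotent subgroup under evaluation at
$t=\infty$. It contains the root subgroups $U_s$, $s\in\Sigma$, for the negatives
of the simple affine roots. There is a projection homomorphism
$U^-\to\prod U_s$. Take coordinates on the $U_s$ from a Chevalley basis, and let
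$\psi:U^-\to\mathbb G_a$ be their sum.

Let $N_\Omega$ be the preimage of $\Omega$ in $N_G(T)(k[t^{\pm1}])$. It normalizes
$I$ and $U^-$, and it permutes the $U_s$.

\begin{Lem}\label{lifts}
Some subgroup $\tilde\Omega\subset N_\Omega$ fixes $\psi$ and maps onto $\Omega$
with finite kernel $\Gamma_0\subset T$.
\end{Lem}

\begin{proof}
First let $G$ be simple and adjoint, and work over $\Z$. The coordinates come from
root vectors $f_1,\dots,f_r$ and $t^{-1}e_\theta$, where $\theta$ is the highest
root. A lift $n\in N_G(T)(\Z[t^{\pm1}])$ of $\omega\in\Omega$ permutes these
vectors up to sign. After multiplying $n$ by an element of $T(\Z)$, we may assume
that the sign is $+$ whenever the image is one of the $f_i$.

Put $f=\sum f_i$. Then $n$ conjugates $f+t^{-1}e_\theta$ to
$f\pm t^{-1}e_\theta$. Both elements lie on the Kostant slice over $\mathbb Q(t)$,
so they are equal by (Q2). Hence all signs are $+$, and $n$ fixes $\psi$.

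For general $G$, reduce such elements modulo $p$ and lift them from the adjoint
group. This is possible over $\overline{\mathbb F}_p$, because $T$ surjects onto
the adjoint torus. Do so for a finite set of generators of $\Omega$. The lifts
are defined over a finite field $\mathbb F_q$, so the group they generate meets
$T$ inside $T(\mathbb F_q)$.
\end{proof}

\begin{Prop}\label{conD}
The category $\Dhat$ satisfies (D).
\end{Prop}

\begin{proof}[Proof in positive characteristic]
Put $\Gamma=\tilde\Omega\ltimes U^-$, and extend $\psi$ by zero on $\tilde\Omega$.
The quotient $U^-\bs G(F)/I^0$ is an algebraic stack: it classifies $G$-bundles
on $\mathbb P^1$ with unipotent reductions at $0$ and $\infty$. Hence
$\Gamma\bs G(F)/I^0$ is also algebraic. We consider sheaves on it, and on its
analogues for parahoric subgroups, twisted by the Artin--Schreier sheaf of $\psi$.
The Hecke categories act on such sheaves by right convolution.

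The $U^-$-orbits on $\Fl$ are indexed by $W$. If $\ell(w)>0$, then
$w^{-1}U_sw\subset I^0$ for some $s$, and $\psi$ is nontrivial on $U_s$. So
twisted sheaves have zero stalks and costalks on the stratum of $w$. This has two
consequences.
\begin{itemize}
\item Twisted sheaves on $\Gamma\bs G(F)/I^0$ are the same as sheaves on its open
stratum $\Gamma\bs U^-N_\Omega I^0/I^0=\Gamma_0\bs T$. The same holds for $I$ in
place of $I^0$.
\item There are no nonzero twisted sheaves on $\Gamma\bs G(F)/P_s$, where
$P_s\supset I$ is the minimal parahoric subgroup of $s\in\Sigma$. Indeed, every
coset in $W/\langle s\rangle$ contains an element of positive length.
\end{itemize}

Let $c$ be the twisted sheaf on $\Gamma\bs G(F)/I$ that corresponds to the constant
sheaf on the open stratum. By the second point, $c*IC_s=0$. The triangle
$IC_s\to j_{s*}\to j_{e*}$ then gives $c*j_{s*}\cong c$. Convolution with
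$j_{\omega*}$ is right translation by $\omega$, which preserves $c$. Hence
$c*j_{w*}\cong c$ for all $w$.

It follows that the category $\cW$ generated by $\pi^*c$ is stable under
$D_{I^0I^0}$. This is the category of unipotent complexes on the torus
$\Gamma_0\bs T$. Pull-back along the isogeny $T\to\Gamma_0\bs T$ identifies it
with the corresponding category for $T$, compatibly with convolution by sheaves
on $T$. Let $E\in\Ind\cW$ correspond to $\cL$. Then
$\End^\bullet(\one)\to\End^\bullet(E)$ is an isomorphism, and $\pi_*E=c$. By
\eqref{red},
\[
\pi_*(E*\nabla_w)\cong c*j_{w*}\cong c .
\]
So $E*\nabla_w\cong E$ by \eqref{nak}.
\end{proof}

\begin{proof}[Proof in characteristic zero]
We use the usual specialization argument (cf.\ \cite[\S6.1]{BBD}) to show that the
monoidal category $D_{I^0I^0}$, with its costandard objects, is the same over $k$
and over $\overline{\mathbb F}_p$, for $p\ne l$. By Verdier duality we may work
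with the $!$-version of convolution, which commutes with base change.

Let $\mathfrak o$ be the strict henselization of $\Z$ at $p$; it maps to both fields.
Over $\mathfrak o$, take the category generated by pull-backs to $\Flt$ of those
$I$-equivariant complexes on $\Fl$ that are universally locally acyclic over
$\mathfrak o$. It is closed under convolution, because the convolution map for
$\Fl$ is ind-proper.

The category contains the pull-backs of $j_{w!}$ and $j_{w*}$, and these commute
with base change. The reason is that a Bott--Samelson resolution compactifies
each orbit by a relative normal crossing divisor. Each of the two families
generates the category, since an equivariant locally acyclic complex has constant
cohomology sheaves on every orbit. Finally,
$\Hom^\bullet(\pi^*j_{x!},\pi^*j_{y*})$ is $H^\bullet(T)$ for $x=y$ and zero
otherwise, both over $\mathfrak o$ and over each geometric point. So restriction
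to either field is a monoidal equivalence.
\end{proof}

Theorem \ref{crit} now gives
\begin{equation}\label{conSB}
\Dhat\cong K^b(\SB_{\Shat})^\natural .
\end{equation}

\section{Coherent sheaves on the Steinberg variety}\label{sec:coh}

Only the dual group occurs in this section, so we write $G$ and $\fg$ for $\LG$ and
$\Lg$. Choose $T\subset B\subset G$ so that the roots of $B$ are \emph{negative}.
Let $\fb=\ft\oplus\fn$ be the Lie algebra of $B$, so that $\gt/G=\fb/B$ and
$S=\cO(\ft)$.

Put $\cC=D^b(Coh^G(St))$. Its unit is the structure sheaf of the diagonal. The map
$\gt\to\ft$ gives a homomorphism $S\to\End(\one)$. Let $\theta_\lambda\in\cC$ be
the line bundle $\cO(\lambda)$ on the diagonal, associated with the character
$\lambda$ of $B$.

\subsection{Simple reflections}
Fix $s\in\Sigma_f$, with simple root $\alpha$ and minimal parabolic subgroup $P$.
Let $p:\gt\to\gt_P=G\times^P\operatorname{Lie}P$ be the natural map. Let
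$\cO_s\in\cC$ be the structure sheaf of $\gt\times_{\gt_P}\gt$. Then
$X*\cO_s=p^*p_*X$, where $p$ acts on the second factor.

Let us write this scheme in coordinates. Take the first Borel subgroup to be $B$,
and the second to be its conjugate by $\exp(uE_\alpha)$. Let $x\in\fb$ have
components $h\in\ft$ and $fE_{-\alpha}$. Then $x$ lies in the second Borel
subalgebra exactly when
\begin{equation}\label{eqn}
u\,(\alpha(h)-uf)=0 .
\end{equation}
So there are two components: the diagonal $u=0$, and a smooth variety $Z_s$. They
meet along the divisor $D$ of the diagonal given by $\alpha=0$. We read off three
facts.
\begin{itemize}
\item $Z_s$ lies over the graph of $s$ in $\ft\times\ft$.
\item Either projection $Z_s\to\gt$ is the blow-up of the smooth locus
$\alpha(h)=f=0$, which contains no regular elements.
\item The ideal of the diagonal is $\cO_{Z_s}(-D)$. The ideal of $Z_s$ is
generated by the sum of the two pull-backs of $\alpha$, and it is isomorphic to
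$\one$.
\end{itemize}
Put $\nabla_s=\cO_{Z_s}$ and $\Delta_s=\cO_{Z_s}(-D)$. We obtain exact triangles
\begin{equation}\label{rk1}
\one\to\cO_s\to\nabla_s,\qquad\Delta_s\to\cO_s\to\one,\qquad
\Delta_s\to\nabla_s\to\Cone(\alpha).
\end{equation}
The map $\cO_s\to\one$ induces the counit $p^*p_*\to\id$.

\begin{Lem}\label{bern}
a) The objects $\nabla_s$ and $\Delta_s$ are mutually inverse.

b) If $s\lambda=\lambda$, then
$\theta_\lambda*\nabla_s\cong\nabla_s*\theta_\lambda$. If
$s\lambda=\lambda-\alpha$, then
$\theta_\lambda\cong\nabla_s*\theta_{s\lambda}*\nabla_s$.
\end{Lem}

\begin{proof}
a) Since $Z_s\to\gt$ is a blow-up with smooth center, $p_*\nabla_s$ is the
structure sheaf of the graph of $p$. Hence $p^*p_*\nabla_s=\cO_s$, and the counit
is the restriction map $\cO_s\to\nabla_s$. Its fiber is $\nabla_s*\Delta_s$, and by
\eqref{rk1} this fiber is $\one$. Exchanging the two factors of $St$ gives
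$\Delta_s*\nabla_s\cong\one$.

b) In the first case $\cO(\lambda)$ descends to $G/P$. In the second case its
direct image on $G/P$ has rank two, and the pull-back of this bundle to $G/B$ has
subbundle $\cO(s\lambda)$ and quotient $\cO(\lambda)$. The resulting map
$\cO(s\lambda,0)\to\cO(0,\lambda)$ on $G/B\times_{G/P}G/B$ vanishes exactly along
the diagonal, to order one. So
$\Delta_s\cong\theta_{s\lambda}*\nabla_s*\theta_{-\lambda}$.
\end{proof}

\subsection{The weight estimate}
Let $\cC_f\subset\cC$ be generated by the products of the objects $\cO_s$,
$s\in\Sigma_f$, including the empty product. It is closed under convolution and
contains $\nabla_s$ and $\Delta_s$.

For a smooth $T$-variety $M$, let $M^\ft\subset\ft\times M$ be the derived zero
locus of the vector field defined by the action. Its structure sheaf is the
Koszul complex $\bigoplus_iS\otimes\Omega^i_M[i]$. The construction is functorial
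in $M$, and $(M\times M')^\ft=M^\ft\times_\ft M'^\ft$. We have
\[
\ft\times_\fg\gt=(G/B)^\ft,\qquad \ft\times_\fg\gt_P=(G/P)^\ft .
\]
Pull back the first factor of $St/G$ along $\ft/T\to\fb/B$. This takes
$X\in\cC$ to a $T$-equivariant complex $X_0$ on $(G/B)^\ft$. By base change,
$(X*\cO_s)_0=p^*p_*X_0$, and $\one_0$ is the structure sheaf of
$\ft\times\{B\}$.

Let $U^+$ be the unipotent subgroup with positive roots. For $w\in W_f$, let
$C^w=U^+wB/B$ be the opposite Schubert cell; thus $C^e$ is open. Using cohomology
with support in a locally closed subset, define
\[
\Gamma_w(X)=R\Gamma_{C^w}(X_0),\qquad N_w(X)=\Gamma_w(X)^T .
\]
These are complexes of $S$-modules. Note that $\Gamma_e(\one)=S$, and
$\Gamma_w(\one)=0$ for $w\ne e$.

Write $\mu\le0$ if $-\mu$ is a sum of positive roots, possibly empty. Call a
$T$-equivariant complex of $S$-modules \emph{nonpositive} if all weights of its
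cohomology are $\le0$. A tensor product over $S$ of nonpositive complexes is
nonpositive, and its weight zero part is the tensor product of the weight zero
parts.

\begin{Prop}\label{weights}
Let $X\in\cC_f$.

a) The complexes $\Gamma_w(X)$ are nonpositive.

b) If $ws>w$, then $N_w(X*\Delta_s)\cong N_{ws}(X)$, functorially in $X$.

c) We have $\Hom^\bullet(X,\theta_\lambda)=0$ unless $\lambda\le0$. Moreover,
$\RHom(X,\one)\cong\RHom_S(N_e(X),S)$, functorially in $X$.
\end{Prop}

\begin{proof}
a) The claim holds for $\one$, and it is preserved by shifts, cones and summands.
So it suffices to deduce it for $X*\cO_s$ from the claim for $X$.

Let $ws>w$, and let $C'=U^+wP/P$. Let $U_P^+\subset U^+$ be the unipotent radical
of the parabolic subgroup opposite to $P$. The cell $C'$ is closed in the affine
chart $wU_P^+P/P$. Over this chart, the map $(wv,g)\mapsto wvgB$, for
$v\in U_P^+$ and $g\in P$, trivializes the $\mathbb P^1$-bundle $G/B\to G/P$
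equivariantly for $T$. In this trivialization
\[
C^w=C'\times\mathbb A^1,\qquad C^{ws}=C'\times\{\infty\},
\]
and the coordinate $u$ on $\mathbb A^1$ has weight $-w\alpha<0$.

Put $K=R\Gamma_{C'}(p_*X_0)$. There is an exact triangle
\begin{equation}\label{cousin}
\Gamma_{ws}(X)\to K\to\Gamma_w(X),
\end{equation}
so $K$ is nonpositive. By the product decomposition,
\[
\Gamma_w(X*\cO_s)=K\otimes_SK_0,\qquad\Gamma_{ws}(X*\cO_s)=K\otimes_SK_\infty .
\]
Here $K_0$ is the cohomology of the structure sheaf of $(\mathbb P^1)^\ft$ over
$\mathbb A^1$, and $K_\infty$ is its cohomology with support at $\infty$. As
$S$-modules, their terms have the following bases:
\[
K_0:\ \ u^n,\ u^n\,du\ \ (n\ge0);\qquad\qquad
K_\infty:\ \ u^{n+1},\ u^n\,\frac{du}{u}\ \ (n\ge0).
\]
All these weights are $\le0$. This proves a).

b) The weight zero part of $K_0$ is $S\cdot1$. Hence $N_w(X*\cO_s)=K^T$. The counit
$X*\cO_s\to X$ induces the restriction map $K^T\to N_w(X)$. Its fiber is
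$N_w(X*\Delta_s)$ by \eqref{rk1}, and it is $N_{ws}(X)$ by \eqref{cousin}.

c) Let $L$ be the pull-back of $X$ to the diagonal $\fb/B$. It is a bounded above
complex with coherent cohomology. Put $L^\vee=\RHom_{\cO(\fb)}(L,\cO(\fb))$. By
adjunction and the Chevalley--Eilenberg complex,
\begin{equation}\label{CE}
\RHom(X,\theta_\lambda)=R\Gamma(B,L^\vee\otimes\lambda)
=\big(\textstyle\bigwedge^\bullet\fn^*\otimes L^\vee\otimes\lambda\big)^T .
\end{equation}

The restriction $L|_\ft$ is the restriction of $X_0$ to $\ft\times\{B\}$. So it
equals $\Gamma_e(X)\otimes_{\cO}S$, where $\cO$ is the algebra of functions on
$(C^e)^\ft$. This algebra is the sum of $S$ and an ideal with strictly negative
weights. By a) and the bar resolution, $L|_\ft$ is nonpositive, and its weight
zero part is $N_e(X)$.

Represent $L$ by a bounded above complex of $T$-equivariant free
$\cO(\fb)$-modules of finite rank. Filter $L^\vee$ by the powers of the ideal of
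$\ft\subset\fb$. The associated graded complex is
\[
\RHom_S(L|_\ft,S)\otimes\Sym(\fn^*).
\]
The weights of $\fn^*$ are strictly positive, so the filtration is finite in each
degree and each weight. Therefore the cohomology of $L^\vee$ has only weights
$\ge0$, and the weight zero part of $L^\vee$ is $\RHom_S(N_e(X),S)$.

It follows that \eqref{CE} vanishes unless $\lambda\le0$. For $\lambda=0$ only
$\bigwedge^0\fn^*$ contributes, which gives the stated formula.
\end{proof}

\begin{Cor}\label{finite}
a) $\End^\bullet(\one)=S$.

b) For a reduced expression $w=s_1\cdots s_n$ in $W_f$, the object
$\nabla_w=\nabla_{s_1}*\dots*\nabla_{s_n}$ depends, up to isomorphism, only on $w$.

c) $\Hom^\bullet(\one,\nabla_w)=0$ for $w\in W_f$, $w\neq e$.
\end{Cor}

\begin{proof}
For $X\in\cC_f$, parts c) and b) of the proposition give functorial isomorphisms
\begin{align*}
\RHom(X,\nabla_{s_1}*\dots*\nabla_{s_n})
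&\cong\RHom(X*\Delta_{s_n}*\dots*\Delta_{s_1},\one)\\
&\cong\RHom_S(N_w(X),S).
\end{align*}
The last expression depends only on $w$, so b) follows from Yoneda's lemma in
$\cC_f$. Taking $X=\one$ gives a) and c).
\end{proof}

\subsection{Generators}
Let $m\in D^b(Coh^G(St'))$ be the structure sheaf of the graph of $\Nt\to\gt$.
Then $X*m$ is the pull-back of $X$ to $St'$.

\begin{Lem}\label{gen}
The objects $\theta_\lambda*\nabla_w$, for $\lambda\in\Lambda$ and $w\in W_f$,
generate $\cC$. The objects $\theta_\lambda*\nabla_w*m$ generate
$D^b(Coh^G(St'))$.
\end{Lem}

\begin{proof}
Let $St_w\subset St$ be the preimage of the $G$-orbit of $w$ in $G/B\times G/B$.
Then $St_w/G=(\fb\cap{}^w\fb)/(B\cap{}^wB)$ is the quotient of a vector space by a
solvable group. This stack is smooth and has finite cohomological dimension.
Every coherent sheaf on it is a quotient of the vector bundle attached to a
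representation. Hence its derived category is generated by the line bundles
$\cO(\lambda)$.

The object $\nabla_w$ is supported over the closure of the orbit of $w$. We claim
that, away from the boundary of this orbit, it equals $\cO_{St_w}$. A pair of
Borel subalgebras in position $w$ is joined by a unique gallery
$\fb_0,\dots,\fb_n$ of the chosen reduced type. For this gallery,
$(\fb_0\cap\fb_{i-1})+(\fb_{i-1}\cap\fb_i)=\fb_{i-1}$ and
$\fb_0\cap\fb_{i-1}\cap\fb_i=\fb_0\cap\fb_i$. So the intersections which compute
the convolution are transversal, and the claim follows.

Now induct on closed unions of strata. Modulo complexes supported on the smaller
union, we get the complexes on an open subset supported on a single $St_w$. These
are generated by the sheaves $\cO_{St_w}(\lambda)$, which are the images of our
objects.

The same proof applies to $St'$. Indeed, $St_w\to\ft$ is smooth, and its fiber over
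$0$, modulo $G$, is $(\fb\cap{}^w\fn)/(B\cap{}^wB)$.
\end{proof}

\subsection{Verification of the criterion}

\begin{Prop}\label{cohABCD}
The category $\cC$ satisfies the hypotheses of Theorem \ref{crit} with $R=S$.
\end{Prop}

\begin{proof}
Suppose first that $G$ is the product of a simply connected group and a torus. By
Lemma \ref{bern}, Corollary \ref{finite}(b) and (Q1), there is a homomorphism from
$Br$ to the group of isomorphism classes of invertible objects of $\cC$. Let
$\nabla_w$ be the image of $\tilde w$. Products of the $\nabla_w^{\pm1}$ generate
$\cC$ by Lemma \ref{gen}.

(A) The first part holds by construction. The second holds because $Z_s$ lies
over the graph of $s$, and $\theta_\lambda$ lies over the diagonal of $\ft\times\ft$.

(B) For $s\in\Sigma_f$ this is \eqref{rk1}. Every other $\tilde s$ is conjugate in
$Br$ to a finite one, as observed in \cite{BM}. Indeed, if the corresponding simple
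factor of $G$ has nontrivial center, an element of $\Omega$ moves the affine node.
In the remaining types $G_2$, $F_4$, $E_8$, the affine node is joined to a finite
node by a simple edge, and the braid relation gives the conjugacy. Now conjugate
the triangle and use (A).

(C) For $w\in W_f$ this is Corollary \ref{finite}(c). Otherwise
$w\in W_f\lambda W_f$ for a dominant $\lambda\neq0$. Each element of this double
coset has the form $xw_{\min}y$, where $w_{\min}$ is the shortest element,
$x,y\in W_f$, and lengths add. Hence $\nabla_w\cong X*\theta_\lambda*Y$, where
$X$ and $Y$ are products of the $\nabla_s^{\pm1}$, $s\in\Sigma_f$. Therefore
\[
\Hom^\bullet(\one,\nabla_w)=\Hom^\bullet(X^{-1}*Y^{-1},\theta_\lambda).
\]
A nonzero dominant weight is never $\le0$. So this vanishes by Proposition
\ref{weights}(c).

(D) The category $\cC$ acts on quasi-coherent complexes on
$\fs\times_\fg\gt$, which is $\ft$ by (Q2). Take $E=\cO_\ft$, so that
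$\End^\bullet(E)=S$. Over $\fs$, both projections of $Z_s$ are isomorphisms. Hence
$E*\nabla_s$ and $E*\theta_\lambda$ are line bundles on $\ft$, and so are
isomorphic to $E$.

A general $G$ is the quotient of a group $G'$ of the above kind by a finite
central subgroup. Then $\cC$ is the full monoidal subcategory of
$D^b(Coh^{G'}(St))$ on which this subgroup acts trivially. It contains $\nabla_w$
for all $w$ in the extended affine Weyl group of $G$. Conditions (A)--(D) are
inherited, and Lemma \ref{gen} applies to $G$ directly.
\end{proof}

Theorem \ref{crit} now gives
\begin{equation}\label{cohSB}
\cC\cong K^b(\SB_S)^\natural .
\end{equation}

\section{The equivalences}\label{sec:eq}

We return to the notation of the introduction, keeping $\cC=D^b(Coh^{\LG}(St))$.

\subsection{Equivalence \eqref{I0I0}}
The left and right actions of $S^{W_f}$ on an object of $\SB_S$ agree. So
tensoring over $S^{W_f}$ with $\Shat^{W_f}$ is a monoidal functor
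$\SB_S\to\SB_{\Shat}$. A morphism $M\to N$ in $\cA_S$ is the same as an element of
the kernel of
\[
\Hom_S(M,N)\to\bigoplus_{x\ne y}\Hom_Q(M_x,N_y),
\]
because right linearity is then automatic. Since $\Shat$ is flat over $S$, our
functor tensors the spaces of morphisms with $\Shat$.

By \eqref{conSB} and \eqref{cohSB} we obtain a monoidal functor
$\Phi:\cC\to\Dhat$. Its image generates $\Dhat$, and
\begin{equation}\label{bc}
\Hom^\bullet(X,Y)\otimes_S\Shat\cong\Hom^\bullet(\Phi X,\Phi Y).
\end{equation}

Let $A=\one\otimes_S\K\in\cC$ be the structure sheaf of the diagonal copy of $\Nt$.
Then $\Phi(A)=\one\otimes_{\Shat}\K$ is the constant sheaf $\K_T[r]$ on the unit
orbit.

The category $D^b(Coh^{\LG}_\cN(St))$ is the full subcategory of $\cC$ on whose
objects $\fm$ acts nilpotently. Such an object is a summand of its tensor product
with the Koszul complex on high powers of the coordinates. So this subcategory is
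generated by the objects $A*X$, $X\in\cC$.

By \eqref{bc}, $\Phi$ is fully faithful on it. The image is therefore the
subcategory generated by the objects $\Phi(A)*Y$, $Y\in\Dhat$. These objects lie in
$D_{I^0I^0}$. Up to shift they include all the
$\pi^*j_{w*}$, which generate $D_{I^0I^0}$. This proves \eqref{I0I0}, together with
its monoidal structure.

\subsection{Equivalences \eqref{I0I} and \eqref{II}}
Let $(\cM,\cD)$ denote either of the two pairs
\[
\big(D_{I^0I},\ D_{II}\big),\qquad
\big(D^b(Coh^{\LG}(St')),\ DGCoh^{\LG}(\Nt\Ltimes_{\Lg}\Nt)\big).
\]
In both cases $\cM$ is a $(\cC,\cD)$-bimodule; in the first, $\cC$ acts through
$\Phi$. In both cases we have defined an object $m\in\cM$. Let $q:\cD\to\cM$ be the
functor $Y\mapsto m*Y$.

\begin{Lem}\label{morita}
a) The objects $X*m$, $X\in\cC$, generate $\cM$.

b) The functor $X\mapsto\Hom(X*m,m)$ on $\cC$ is represented by $A$.

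c) The functor $q$ is monadic. Let $q^L$ be its left adjoint, and let $A$ act on
$q(Y)$ through the evaluation map $A*m\to m$. Then, for $N\in\cM$, the map
$A*N\to qq^LN$ induced by the unit of adjunction is an isomorphism.
\end{Lem}

\begin{proof}
a) This follows from \eqref{red} in the first case and from Lemma \ref{gen} in the
second.

b) We exhibit a dual $m^\vee$ of $m$. On the constructible side, $m^\vee$ is the
skyscraper $\K[r]$ at the unit double coset in $I\bs G(F)/I^0$. On the coherent side,
it is the transpose of $m$, a sheaf on $\Nt\times_{\Lg}\gt$. Then $m*m^\vee$ is
$\Phi(A)$ or $A$, respectively. Let $\eta:\one\to m*m^\vee$ be induced by $S\to\K$.

The object $m^\vee*m\in\cD$ is the direct image of $\K[r]$ under $pt\to BT$ in the
first case. In the second it is the structure sheaf of $\Nt\Ltimes_{\gt}\Nt$. In
both cases it lies in degrees $\le0$, and its $H^0$ is the unit of $\cD$. Let
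$\varepsilon:m^\vee*m\to\one_\cD$ be the truncation map.

The cohomology of $m*m^\vee*m$ is $m\otimes\operatorname{Tor}^S_\bullet(\K,\K)$. Both
maps in $m\to m*m^\vee*m\to m$ are isomorphisms on $H^0$, so the composition is an
isomorphism. The same holds for $m^\vee$. After rescaling $\varepsilon$, the maps
$\eta$ and $\varepsilon$ therefore satisfy the triangle identities.

Hence $\Hom(X*m,m)=\Hom(X,m*m^\vee)$, and the evaluation map is
$\id_m*\,\varepsilon$. This proves b) on the coherent side. On the constructible
side we also use \eqref{bc}, noting that $\Hom^\bullet(X,A)$ is $\fm$-torsion.

c) On the constructible side, $q$ is pull-back along the $T$-torsor
$I^0\bs\Fl\to I\bs\Fl$. It is monadic by (Q3)(iii), applied to finite closed unions
of orbits. On the coherent side, $q$ is direct image under the closed embedding
$\Nt\Ltimes_{\Lg}\Nt\to St'$, which has finite Tor dimension. It is monadic because
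this map is affine, and because a complex is coherent exactly when its direct
image is.

By the proof of b), $q^L=m^\vee*-$. The map in question is the composition
\[
m*m^\vee*N\xrightarrow{\ \eta\ }m*m^\vee*m*m^\vee*N
\xrightarrow{\ \varepsilon\ }m*m^\vee*N ,
\]
which is the identity by a triangle identity.
\end{proof}

We can now finish the proof of Theorem \ref{main}. The category $\cC$ is generated
by invertible objects, so all its objects have duals. By Lemma \ref{morita}(a,b)
and (Q3)(ii), each of the two categories $\cM$ is equivalent, as a $\cC$-module, to
the category of compact right $A$-modules in $\Ind\cC$.

The two algebra structures on $A$ arising in this way agree. Indeed, $A$ lies in
the full monoidal subcategory generated by $\one$, which is the category of
perfect complexes of $S$-modules. There $A$ is the module $S/\fm$, whose algebra
structure is unique up to isomorphism.

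We thus obtain an equivalence \eqref{I0I} of $\cC$-modules. Since \eqref{I0I0} is
the restriction of $\Phi$, it intertwines the actions of the categories
\eqref{I0I0}.

Next, the right action of $\cD$ on $\cM$ is a monoidal functor
\begin{equation}\label{act}
\cD^{\rm rev}\to\Fun_\cC(\cM,\cM),
\end{equation}
where ``rev'' reverses the product. By (Q3)(ii), the target is the category of left
$A$-modules in $\cM$, and \eqref{act} sends $Y$ to $q(Y)$ with its action of $A$.
By Lemma \ref{morita}(c) and (Q3)(iii), the functor \eqref{act} is an equivalence.

So on both sides $\cD^{\rm rev}$ is the monoidal category of $\cC$-linear
endofunctors of $\cM$. Transporting endofunctors along \eqref{I0I} gives the
monoidal equivalence \eqref{II}. By construction, \eqref{I0I} intertwines the
actions of the categories \eqref{II}. \qed

\section{Further properties}

The functor $\Phi$ takes the action of $S$ to the logarithm of monodromy. It
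preserves the objects $T_s$ and $\nabla_\omega$, because on both sides they
correspond to $B_s$ and $R_\omega$. Since $\nabla_s$ is the cone of a generator of
the rank one module $\Hom(\one,T_s)$, it preserves every $\nabla_w$. In particular,
$\cO_{Z_s}$ goes to the costandard sheaf of $s$. The line bundle $\cO(\lambda)$ on the
diagonal goes to the Wakimoto sheaf $\nabla_\mu*\nabla_\nu^{-1}$, where
$\lambda=\mu-\nu$ with $\mu$ and $\nu$ dominant. These are the expected values.

The construction depends on the Whittaker data and on the other auxiliary choices
made above. We have not compared $\Phi$ with the functor of \cite{B} beyond these
objects, and Theorem \ref{main} does not require such a comparison. The further
results of \cite{B}, on central sheaves, Iwahori--Whittaker categories and
$t$-structures, are neither used nor reproved here.

\end{document}
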